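# Optimal Spectral Sparsification under Pure Differential Privacy

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time, pure $\varepsilon$-differentially private algorithm that takes a weighted $n$-vertex graph $G$ and releases a weighted graph $H$ such that, with high probability,

$$(1-\gamma)L_G-\frac{\operatorname{polylog} n}{\gamma\varepsilon}I\ \preceq\ L_H\ \preceq\ (1+\gamma)L_G+\frac{\operatorname{polylog} n}{\gamma\varepsilon}I\qquad\text{for all }\gamma\in(0,1].$$

This trade-off is optimal up to logarithmic factors. Previous spectral guarantees had worst-case additive error polynomial in $n$, even under approximate privacy.

In particular, every cut $S$ is preserved with additive error $\tilde O(|S|/(\gamma\varepsilon))$, where the recent optimal cut-release algorithms give $\tilde O(n/(\gamma\varepsilon))$. The Laplacian of a graph of maximum degree $\Delta$ is released with the optimal operator-norm error $\tilde O(\sqrt\Delta/\varepsilon)$. The algorithm needs no trusted curator: it runs in the interactive local model.

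## 1. Introduction

A *graph* on $V=[n]$ is a symmetric nonnegative matrix $G$ with zero diagonal. Its degree vector is $d_G=G\mathbf 1$, its Laplacian is $L_G=\operatorname{diag}(d_G)-G$, and $\operatorname{cut}_G(S)=\mathbf 1_S^\top L_G\mathbf 1_S$.

Two graphs are *neighbors* if $\sum_{i<j}|G_{ij}-G'_{ij}|\le1$. An algorithm $\mathcal M$ is $(\varepsilon,\delta)$-DP if
$$\Pr[\mathcal M(G)\in O]\le e^\varepsilon\Pr[\mathcal M(G')\in O]+\delta$$
for all neighbors and all events $O$. The case $\delta=0$ is *pure* privacy. In the *interactive local model*, vertex $i$ sees only row $i$ of $G$ and its own private randomness. It exchanges messages with an untrusted analyst, and the whole transcript must be private.

### 1.1 Previous results

**Individual cut problems.** Dalirrooyfard, Mitrović and Nevmyvaka [DMN23] gave a pure-DP algorithm for minimum $s$-$t$ cut with additive error $O(n/\varepsilon)$, and proved an $\Omega(n)$ lower bound. For multiway $k$-cut they obtained $2\,\mathrm{OPT}+\tilde O(n/\varepsilon)$. Chandra, Dinitz, Fan and Zou [CDFZ24] obtained $1.2965\,\mathrm{OPT}+\tilde O(nk/\varepsilon)$.

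**All cuts at once.** A private synthetic graph handles all such problems together. With purely additive error, the right bound for $m$ edges is $\tilde O(\sqrt{mn}/\varepsilon)$ [EKKL20, LUZ24]. When a factor $1\pm\gamma$ is allowed, the additive error achievable in polynomial time fell from $\tilde O(n^{3/2})$ [GRU12] to:

- $n^{5/4+o(1)}$, by Aamand et al. [ACD+25];
- $n^{13/12+o(1)}$ for unweighted graphs, by Fan et al. [FLP+26];
- $O(n\log^7n/(\gamma\varepsilon))$, by Eliáš et al. [EKK+26];
- the optimal $\Theta(n\log n/(\gamma\varepsilon))$, by Liu and Meng [LM26].

These four results need $\delta>0$ and a trusted curator. Under pure privacy, nearly linear error was known only in exponential time [BBDS12, EKKL20]. Also, an additive error of order $n$ says nothing about cuts of value $o(n)$.

**Spectral approximation.** The stronger goal, in the sense of Spielman and Teng [ST11], is

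$$|x^\top(L_H-L_G)x|\le\gamma\,x^\top L_Gx+\lambda\|x\|^2\qquad\text{for all }x\in\mathbb R^n. \tag{1}$$

Blocki, Blum, Datta and Sheffet [BBDS12] gave an $(\varepsilon,\delta)$-DP sketch with this accuracy and $\lambda=\tilde O(1/(\gamma\varepsilon))$ for any *one fixed* query. For all $x$ simultaneously, the best general bound was $\lambda=\tilde O(\sqrt n/\varepsilon)$ [AU19, UUA21]. This is also the error of adding independent noise to every pair.

For maximum unweighted degree $\Delta$, Liu, Upadhyay and Zou [LUZ24] obtained $\gamma=0$ and $\lambda=\tilde O(\Delta/\varepsilon)$. They asked how to close the gap to the lower bound, which is of square-root order in the degree. Fan et al. [FLP+26] gave further degree-sensitive spectral estimators, which underlie their cut bound above. They also proved that $\lambda=\Omega(\sqrt n)$ is necessary for $\gamma=0$, even at constant average degree.

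### 1.2 New results

Throughout, $n\ge2$, $0<\beta\le1/2$ and $\Lambda=\log(n/\beta)$.

**Theorem 1.** For every $\varepsilon>0$ there is a pure $\varepsilon$-DP algorithm, running in time $\operatorname{poly}(n,\Lambda)$, with the following guarantee. On any graph $G$ it outputs a graph $H$ such that, with probability at least $1-\beta$,

$$|x^\top(L_H-L_G)x|\ \le\ \gamma\,x^\top L_{\bar G}\,x+\frac{\kappa}{\gamma}\|x\|^2\qquad\text{for all }x\in\mathbb R^n\text{ and all }\gamma\in(0,1].$$

Here $\kappa=O(\Lambda^{11}/\varepsilon)$, and $\bar G_{ij}=\min\{G_{ij},\tau\}$ with $\tau=O(\Lambda/\varepsilon)$ and $\tau\le\kappa$. In particular $L_{\bar G}\preceq L_G$. The algorithm works in the interactive local model.

**Corollary 2.** On the event of Theorem 1, the following all hold.

1. **Operator norm.** If every vertex has at most $\Delta\ge1$ neighbors, then $\|L_H-L_G\|\le3\kappa\sqrt\Delta$, whatever the edge weights.
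2. **Cuts of every size.** For all $S$ and $\gamma\in(0,1]$,
$$|\operatorname{cut}_H(S)-\operatorname{cut}_G(S)|\le\gamma\operatorname{cut}_G(S)+\frac\kappa\gamma\min\{|S|,n-|S|\}.$$
If $m_S$ edges cross the cut, the error is also at most $2\kappa(\sqrt{m_S|S|}+|S|)$.
3. **Sparsest cut.** The sparsity $\operatorname{cut}(S)/\min\{|S|,n-|S|\}$ of every cut, balanced or not, is preserved up to a factor $1\pm\gamma$ and additive error $\kappa/\gamma$.
4. **Multiway cut.** For every $k$, running any $\alpha$-approximation algorithm for multiway $k$-cut on $H$ gives a solution of cost at most $(1+\gamma)\alpha\,\mathrm{OPT}+O(\alpha\kappa n/\gamma)$ in $G$.

*Proof.* For item 1, use $L_{\bar G}\preceq2\tau\Delta I$ and $\gamma=\Delta^{-1/2}$. For item 2, let $x$ be the indicator of a side of the cut. Its second bound uses $\operatorname{cut}_{\bar G}(S)\le\tau m_S$ and $\gamma=\min\{1,\sqrt{|S|/m_S}\}$. Item 3 follows by division. For item 4, the cost of a partition is half the sum of the cut values of its parts, so apply item 2 with $\gamma/3$ to each part. ∎

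Theorem 1 reduces the additive term in (1) from $\tilde O(\sqrt n)$ to $\operatorname{polylog}n$ for constant $\gamma$ and $\varepsilon$. Section 7 shows that the theorem and item 1 are optimal up to logarithmic factors, even among inefficient, centralized, approximately private algorithms. To our knowledge, even the weaker cut bound $\tilde O(n/(\gamma\varepsilon))$ is new for polynomial-time pure DP, and for the local model. If a sparse output is wanted, [BSS12] reduces $H$ to $O(n/\gamma^2)$ edges at the cost of another factor $1\pm\gamma$.

We have not optimized the exponent 11. For balanced cuts under centralized approximate DP, [LM26] has the better logarithmic factor. As in [EKK+26], running time refers to the real RAM with exact sampling from standard distributions.

### 1.3 Method

The algorithm accesses the graph through noisy matrix–vector products.

The noisy power method [HR13, HP14] is privately accurate only when its iterates have small coordinates. Our variant permanently deletes any vertex whose coordinate becomes large. An inequality for nested projections (Lemma 4) shows that $O(\log n)$ rounds of deletion certify a spectral bound on the surviving vertices. If the deleted vertices carry much weight, they instead supply a good multiplicative-weights update [HR10, GRU12].

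This learns most of the graph with error relative to the *degrees*. To make the error relative to the *Laplacian*, we decompose the learned graph into expanders. We then use a killed random walk to select vertices on which the true graph satisfies a Poincaré inequality. Each phase resolves half of the remaining weight.

Several ingredients are borrowed. Expander decomposition was used for sparsification in [ST11] and for private cut release in [ACD+25]. Releasing heavy edges first and retiring a constant fraction of the weight per phase both appear in [EKK+26]. Pure privacy comes from the input-smoothing principle of Zou [Zou26]. We prove the version that we need.

## 2. Learning from noisy products

We use the following notation.

- For a graph $A$, its *mass* is $|A|=\sum_{i<j}A_{ij}$.
- For a set $F$ of vertex pairs, $A_F$ keeps only the weights in $F$. For $S\subseteq V$, $A[S]$ is the induced subgraph.
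- For a nonnegative vector $\mu$, we write $\mu(S)=\sum_{i\in S}\mu_i$ and $\langle x,y\rangle_\mu=\sum_i\mu_ix_iy_i$, with norm $\|x\|_\mu$. In matrix products, a weight vector stands for its diagonal matrix.
- $\operatorname{Var}_{\mu,S}(x)=\min_c\sum_{i\in S}\mu_i(x_i-c)^2$.

The **$\sigma$-oracle** for $A$ takes a set $F$ of pairs and a vector $x\in[-1,1]^n$. It returns $A_Fx+\sigma\xi$, where $\xi\sim N(0,I)$ is fresh.

**Theorem 3.** Let $A$ be a graph with all entries at most $\sigma$, and let $1/(2n)\le\gamma\le1/2$. There is a polynomial-time algorithm that makes at most $Q_\gamma=O(\Lambda^{16}/\gamma^2)$ queries to the $\sigma$-oracle and outputs a symmetric matrix $\tilde L$. With probability at least $1-\beta/(4n)$,
$$\pm(\tilde L-L_A)\preceq\gamma L_A+O(\sigma\Lambda^2)\,I .$$

Sections 3–5 prove this theorem. For a large absolute constant $c_0$, put
$$g=c_0\sqrt\Lambda,\qquad R=\lceil c_0\Lambda\rceil,\qquad p=\lceil\log_2(6n)\rceil,\qquad\lambda_0=8\sigma g^2 .$$

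**Failure events.** The analysis has $\operatorname{poly}(n,\Lambda,c_0)$ failure events. Each has conditional probability at most $2e^{-g^2/2}$ or $e^{-0.18R}$, given a failure-free past. They consist of the events that a coordinate of an oracle noise vector $\xi$ exceeds $g$ in absolute value, and the events named in the proof of Lemma 5. For large $c_0$, their union has probability at most $\beta/(4n)$. All accuracy claims below are made outside this union.

On every execution, query vectors are clipped to $[-1,1]^n$. If a step is undefined, or would exceed its query or time bound, the algorithm stops and outputs $0$.

**Degree estimates.** Let $\operatorname{Deg}(F)$ be the answer to the query $(F,\mathbf 1)$, plus $\sigma g\mathbf 1$. Then, coordinatewise,
$$d_{A_F}\le\operatorname{Deg}(F)\le d_{A_F}+2\sigma g\le n\lambda_0. \tag{2}$$

## 3. A power method that deletes vertices

**Lemma 4 (nested projections).** Let $N$ be symmetric. Let $P_0,\dots,P_p$ be orthogonal projections with $\operatorname{range}P_0\supseteq\dots\supseteq\operatorname{range}P_p$. Then
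$$\|P_pNP_p\|^p\le\|P_pNP_{p-1}N\cdots P_1NP_0\|.$$

*Proof.* Assume $\omega=\|P_pNP_p\|>0$. Take a unit eigenvector $v_0\in\operatorname{range}P_p$ of $P_pNP_p$ with eigenvalue $\pm\omega$. Define $v_j=P_{p-j}Nv_{j-1}$ for $1\le j\le p$. Then $\|v_1\|\ge\|P_pNv_0\|=\omega$.

For $1\le j<p$ we have $P_{p-j-1}v_{j-1}=v_{j-1}$, and hence
$$\|v_j\|^2=\langle v_j,Nv_{j-1}\rangle=\langle Nv_j,v_{j-1}\rangle=\langle v_{j+1},v_{j-1}\rangle\le\|v_{j+1}\|\,\|v_{j-1}\|.$$
So the ratios $\|v_j\|/\|v_{j-1}\|$ are nondecreasing, and $\|v_p\|\ge\omega^p$. Finally, $v_p$ is the transpose of the displayed product applied to $v_0$. ∎

**Lemma 5 (certificate and witness).** Let $E$ be a symmetric matrix, accessible through queries $x\mapsto Ex+\sigma\xi$ with $x\in[-1,1]^n$. Let $D$ be a vector with $\lambda_0\le D_i\le2n\lambda_0$. With $O(\Lambda^3)$ queries one can find $S\subseteq V$ and $x,y\in[-1,1]^n$ such that:

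(a) $|v^\top Ew|\le2\|v\|_D\|w\|_D$ for all $v,w$ supported on $S$;

(b) $y^\top Ex\ge D(V\setminus S)/(16gp)$.

*Proof.* Put $a=1/(4g)$. We construct sets $V=S_0\supseteq S_1\supseteq\dots\supseteq S_p=S$. Let $P_j$ be the coordinate projection onto $S_j$.

Given $S_0,\dots,S_{r-1}$, a *run of length $r$* draws $x_0\sim N(0,a^2I)$ and computes
$$z_j=Ex_{j-1}+\sigma\xi_j\quad(1\le j\le r),\qquad x_j=P_jD^{-1}z_j\quad(1\le j<r).$$
Vertex $i$ is *loud* in the run if $|z_{r,i}|\ge aD_i$.

Stage $r$ performs $R$ fresh independent runs of length $r$. It forms $S_r$ by deleting from $S_{r-1}$ every vertex that is loud in at least half of these runs. The total number of queries is at most $Rp^2$.

*The variances stay bounded.* Call a run *ideal* if it is performed without clipping. For fixed sets $S_j$, all vectors in a fresh ideal run are centered Gaussians. We claim, by induction on $r$, that no clipping occurs in stage $r$ and that a fresh ideal run satisfies
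$$\mathbb E\,(z_{r,i}/D_i)^2\le16a^2=g^{-2}\qquad\text{for all }i\in S_r. \tag{3}$$

Condition on the earlier stages, and couple the runs of stage $r$ with ideal runs. By induction, each coordinate of $x_0,\dots,x_{r-1}$ in an ideal run has variance at most $g^{-2}$. It therefore leaves $[-1,1]$ with probability at most $2e^{-g^2/2}$. Outside these failure events, the actual and ideal runs agree.

If $z_{r,i}/D_i$ has variance above $16a^2$, then $i$ fails to be loud in an ideal run with probability at most $2a/(4a\sqrt{2\pi})<1/5$. By Hoeffding's inequality, it is loud in fewer than half of the ideal runs with probability at most $e^{-0.18R}$. Outside these failure events, (3) holds.

*Proof of (a).* Fix the final sets. In a fresh ideal run of length $p$, the vector $P_pD^{-1}z_p$ equals $\Psi x_0$ plus centered noise independent of $x_0$, where
$$\Psi=(P_pD^{-1}E)\cdots(P_1D^{-1}E).$$
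By (3), $a^2\|\Psi\|_F^2\le16a^2n$. Put $N=D^{-1/2}ED^{-1/2}$. Then
$$\|P_pN\cdots P_1NP_0\|=\|D^{1/2}\Psi D^{-1/2}\|\le\sqrt{2n}\cdot4\sqrt n\le2^p.$$
Lemma 4 gives $\|P_pNP_p\|\le2$, which is (a).

*Proof of (b).* Choose a stage $r$ whose deleted set $U$ has $D(U)\ge D(V\setminus S)/p$. By averaging, there is a run of that stage in which the set $U'$ of loud members of $U$ has $D(U')\ge D(U)/2$.

Let $x$ be the vector $x_{r-1}$ of that run. Let $y_i=\operatorname{sign}z_{r,i}$ on $U'$, and $y_i=0$ elsewhere. Since $aD_i\ge2\sigma g$, every $i\in U'$ satisfies
$$y_i(Ex)_i\ge aD_i-\sigma g\ge D_i/(8g).$$
Summing over $U'$ proves (b). ∎

## 4. Error relative to the degrees

**Lemma 6.** Let $0<\theta\le1$. Suppose we are given a set $F$ of pairs, a number $M>0$ with $|A_F|\le M$, and a vector $u\in[0,n\lambda_0]^n$. A procedure $\operatorname{Learn}(F,M,u)$ uses $O(\Lambda^7/\theta^2)$ queries and returns a graph $B$ supported on $F$ and a set $S\subseteq V$. They satisfy $|B|\le M$, $u(V\setminus S)\le M/8$, and
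$$|v^\top(A_F-B)w|\le2\|v\|_D\|w\|_D\quad\text{for all }v,w\text{ supported on }S,\qquad\text{where }D=\theta u+\lambda_0\mathbf 1 .$$

*Proof.* Define a distribution $q$ on $F\cup\{\bot\}$ by $q_e=A_e/M$, with the remaining probability on $\bot$. Maintain a distribution $\pi$ on the same set, initially uniform, and let $B_e=M\pi_e$.

Apply Lemma 5 to $E=A_F-B$. Queries to $E$ are simulated by subtracting $Bx$ from the oracle's answer. If $u(V\setminus S)\le M/8$, return $(B,S)$.

Otherwise $D(V\setminus S)\ge\theta M/8$, so
$$y^\top Ex\ge2M\alpha,\qquad\text{where }\alpha=\theta/(256gp).$$
Put $h_{ij}=(y_ix_j+y_jx_i)/2\in[-1,1]$ and $h_\bot=0$. Since $y^\top Ex=2M\langle q-\pi,h\rangle$, we have $\langle q-\pi,h\rangle\ge\alpha$. Replace $\pi$ by $\pi'\propto\pi e^{\alpha h}$ and repeat.

By Hoeffding's lemma,
$$\mathrm{KL}(q\|\pi)-\mathrm{KL}(q\|\pi')=\alpha\langle q,h\rangle-\log\mathbb E_\pi e^{\alpha h}\ge\alpha\langle q-\pi,h\rangle-\alpha^2/2\ge\alpha^2/2.$$
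Initially $\mathrm{KL}(q\|\pi)\le2\log n$. So there are $O(\Lambda^4/\theta^2)$ updates, each using $O(\Lambda^3)$ queries. ∎

## 5. Error relative to the Laplacian

### 5.1 Two graph lemmas

The first lemma is the standard expander decomposition [KVV04, ST11].

**Lemma 7.** Let $B$ be a graph on $Z$. Let $\mu\ge d_B$ be a positive vector with $\mu(Z)\le2^J\min_i\mu_i$, and let $\phi>0$. In polynomial time one can partition $Z$ into clusters $C$ such that
$$x^\top L_{B[C]}x\ge\phi\operatorname{Var}_{\mu,C}(x)\quad\text{for all }x,$$
and the $B$-weight between clusters is at most $\sqrt{2\phi}\,J\mu(Z)$.

*Proof.* Start with one cluster. If the inequality fails on a cluster $C$, a positive-semidefiniteness test finds a violating vector. Pad the degrees to $\mu$ with self-loops. Cheeger's sweep of the violating vector then finds a nonempty $T\subset C$ with $\mu(T)\le\mu(C)/2$ and $\operatorname{cut}_{B[C]}(T)\le\sqrt{2\phi}\,\mu(T)$.

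Split $C$ along $T$, and charge $\sqrt{2\phi}\,\mu_i$ to each $i\in T$. The weight of a vertex's cluster at least halves whenever the vertex is charged. So each vertex is charged at most $J$ times. ∎

An expander of the learned graph need not be an expander of the true graph, because a few vertices may be placed in the wrong cluster. The next lemma gives a criterion for which vertices to keep.

**Lemma 8 (survival implies a Poincaré inequality).** Let $X$ be a graph on $C$, let $\mu$ be a positive vector, and let $d_X\le b\le\mu/2$. Suppose that $0<\phi\le1$ and
$$x^\top(\operatorname{diag}b-X)x\ge\tfrac\phi2\|x\|_\mu^2\qquad\text{whenever }\langle x,\mathbf 1\rangle_\mu=0 .$$
Put $K=I-\mu^{-1}(\operatorname{diag}b-X)$ and $s=K^t\mathbf 1$, where $t\ge1$ is an integer. Then $K$ is entrywise nonnegative with row sums at most $1$, and:

(a) $\sum_i\mu_i(1-s_i)\le t\sum_i(b_i-d_X(i))$;

(b) for every $S\subseteq\{i:s_i\ge1/2\}$ and every $x$,
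$$\operatorname{Var}_{\mu,S}(x)\le16t\,x^\top L_Xx+32e^{-\phi t}\mu(C)\|x\|_\infty^2 .$$

*Proof.* Let $W=I-\mu^{-1}L_X$. This matrix is stochastic, and $0\le K\le W$ entrywise. Both matrices are self-adjoint for $\langle\cdot,\cdot\rangle_\mu$. Their spectra lie in $[0,1]$, because
$$0\preceq L_X\preceq\operatorname{diag}b-X\preceq2\operatorname{diag}b\preceq\operatorname{diag}\mu .$$

Since $1-z^t\le t(1-z)$ on $[0,1]$, we have $\langle\mathbf 1,(I-K^t)\mathbf 1\rangle_\mu\le t\langle\mathbf 1,(I-K)\mathbf 1\rangle_\mu$. This is (a). The same inequality gives
$$\sum_{i,j}\mu_i(W^t)_{ij}(x_i-x_j)^2=2\langle x,(I-W^t)x\rangle_\mu\le2t\,x^\top L_Xx. \tag{4}$$

By Courant–Fischer, all eigenvalues of $K$ except the largest are at most $1-\phi/2$. By Perron–Frobenius, the largest has a nonnegative eigenvector $\psi$. Put
$$c=\frac{\langle x,\psi\rangle_\mu}{\langle\mathbf 1,\psi\rangle_\mu},\qquad f=x-c\mathbf 1 .$$
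Then $\langle f,\psi\rangle_\mu=0$ and $|c|\le\|x\|_\infty$. Hence
$$\|K^tf\|_\mu^2\le e^{-\phi t}\|f\|_\mu^2\le4e^{-\phi t}\mu(C)\|x\|_\infty^2. \tag{5}$$

For every $i$,
$$s_if_i=\sum_j(K^t)_{ij}(x_i-x_j)+(K^tf)_i .$$
If $s_i\ge1/2$, then Cauchy–Schwarz and the entrywise bound $K^t\le W^t$ give
$$f_i^2\le8\sum_j(W^t)_{ij}(x_i-x_j)^2+8(K^tf)_i^2 .$$
Multiply by $\mu_i$, sum over $i\in S$, and apply (4) and (5). ∎

### 5.2 One phase

Set
$$J=\lceil2\log_2n\rceil,\qquad\phi=\frac1{2(320J)^2},\qquad t=\left\lceil\frac{\log(160n^2)}\phi\right\rceil,\qquad\theta=\frac\gamma{320\,tJ}.$$
Then $t\theta\le1/320$, $\theta\le\phi/2$ and $1/\theta=O(\Lambda^4/\gamma)$.

**Lemma 9.** Suppose we are given $F$ and $M>0$ with $|A_F|\le M\le n^2\sigma$. With $O(\Lambda^7/\theta^2)$ queries one can find $F'\subseteq F$ and a symmetric matrix $\tilde L$ such that
$$|A_{F\setminus F'}|\le M/2\qquad\text{and}\qquad\pm(\tilde L-L_{A_{F'}})\preceq36t\theta\,L_A+10\lambda_0I .$$

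*Proof.* Let $u=\operatorname{Deg}(F)$ and $Y=\{i:u_i>\lambda_0/\theta\}$. Let $F_{\rm hi}$ be the set of pairs of $F$ inside $Y$, and let $F_{\rm lo}=F\setminus F_{\rm hi}$. Each of Steps 1–4 *defers* pairs of total $A$-weight at most $M/8$. The remaining pairs form $F'$.

**Step 1: pairs with a low-degree endpoint.** Let $u'=\operatorname{Deg}(F_{\rm lo})$ and $(B',S')=\operatorname{Learn}(F_{\rm lo},M,u')$. Let $F_1$ be the set of pairs of $F_{\rm lo}$ inside $S'$. Defer the other pairs of $F_{\rm lo}$. Their weight is at most $u'(V\setminus S')\le M/8$.

Put $\tilde L_1=\operatorname{diag}(\operatorname{Deg}(F_1))-B'[S']$. By Lemma 6 and (2),
$$|x^\top(\tilde L_1-L_{A_{F_1}})x|\le2\theta\|x\|_{u'}^2+(2\lambda_0+2\sigma g)\|x\|^2 .$$
Every pair $ij\in F_{\rm lo}$ has an endpoint $i$ with $d_{A_F}(i)\le\lambda_0/\theta$. Using $x_i^2+x_j^2\le3x_i^2+2(x_i-x_j)^2$, we get
$$\|x\|_{u'}^2\le\sum_{ij\in F_{\rm lo}}A_{ij}(x_i^2+x_j^2)+2\sigma g\|x\|^2\le2x^\top L_Ax+\Big(\frac{3\lambda_0}\theta+2\sigma g\Big)\|x\|^2 .$$
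Since $6\sigma g\le\lambda_0$, it follows that
$$\pm(\tilde L_1-L_{A_{F_1}})\preceq4\theta L_A+9\lambda_0I. \tag{6}$$

**Step 2: learn the high-degree part.** Let $(B,S'')=\operatorname{Learn}(F_{\rm hi},M,u)$ and $Z=S''\cap Y$. Defer the pairs of $F_{\rm hi}$ that are not inside $Z$. Their weight is at most $u(V\setminus S'')\le M/8$. If $Z$ is empty, the remaining steps are vacuous.

Write $X=A_{F_{\rm hi}}$ and $E=X-B$. For $i\in Z$, put $\mu_i=4u_i+2d_B(i)$. On $Z$ we have $2(\theta u_i+\lambda_0)\le4\theta u_i\le\theta\mu_i$. So Lemma 6 gives
$$|v^\top Ew|\le\theta\|v\|_\mu\|w\|_\mu\qquad\text{for all }v,w\text{ supported on }Z. \tag{7}$$
For $i\in Z$ we also have $u_i\ge8\sigma g/\theta$, and hence $u_i\le2d_{A_F}(i)$ by (2). Therefore
$$\sigma g\le\theta\mu_i/32,\qquad\mu(Z)\le16M+4M=20M. \tag{8}$$

**Step 3: form clusters.** By (8), $\mu(Z)/\min_i\mu_i\le20n^2\sigma/(32\sigma)\le2^J$. Apply Lemma 7 to $B[Z]$. The $B$-weight between clusters is at most $20M/320=M/16$. By (7), the $X$-weight between clusters exceeds the $B$-weight by
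$$\frac12\Big(\mathbf 1_Z^\top E\mathbf 1_Z-\sum_C\mathbf 1_C^\top E\mathbf 1_C\Big)\le\theta\mu(Z)\le M/16 .$$
Defer the pairs between clusters. Let $F_{\rm in}$ be the set of pairs of $F_{\rm hi}$ that lie inside a cluster.

**Step 4: find a core in each cluster.** Obtain $\operatorname{Deg}(F_{\rm in})$. For $i$ in a cluster $C$, put
$$b_i=\max\{d_{B[C]}(i),\ \operatorname{Deg}(F_{\rm in})_i\}.$$
Since $\operatorname{Deg}(F_{\rm in})_i\le u_i+2\sigma g\le2u_i$, we have $d_{X[C]}\le b\le\mu/2$ on $C$. Also, on $C$,
$$\operatorname{diag}b-X[C]\succeq L_{B[C]}-(X[C]-B[C]).$$
By Lemma 7 and (7), this quadratic form is at least $(\phi-\theta)\|x\|_\mu^2\ge\frac\phi2\|x\|_\mu^2$ whenever $\langle x,\mathbf 1\rangle_\mu=0$. So Lemma 8 applies to every $X[C]$. Let $K$ and $s$ be as in that lemma, taken over all clusters together.

Apply (7) to $\mathbf 1_C$ and a sign vector on $C$. Together with (8), this gives
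$$\sum_{i\in C}\big(b_i-d_{X[C]}(i)\big)\le\sum_{i\in C}|(E\mathbf 1_C)_i|+2\sigma g|C|\le2\theta\mu(C).$$
By Lemma 8(a),
$$\sum_{i\in Z}\mu_i(1-s_i)\le2t\theta\mu(Z)\le M/8. \tag{9}$$

We estimate $s$ using $t$ queries with the pair set $F_{\rm in}$. Start from $\mathbf 1_Z$ and multiply by $K$ a total of $t$ times, clipping to $[0,1]$ after each step. By (8), each step adds error at most $\theta/32$ in each coordinate. Neither $K$ nor clipping increases the sup-norm error. So the result $\hat s$ satisfies $\|\hat s-s\|_\infty\le t\theta/32<1/8$.

Define the *core* of $C$ to be $\{i\in C:\hat s_i\ge5/8\}$. Core vertices have $s_i\ge1/2$. All other vertices of $Z$ have $s_i\le3/4$. By (9), their $\mu$-weight is at most $M/2$, so their $u$-weight is at most $M/8$. Defer the pairs of $F_{\rm in}$ that touch them. The remaining pairs of $F_{\rm in}$ form $F_2$.

**Step 5: estimate the cores.** Obtain $\operatorname{Deg}(F_2)$. For a nonempty core $S$, let
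$$\hat L_S=\operatorname{diag}(\operatorname{Deg}(F_2)|_S)-B[S].$$
By (2), (7) and (8), $|v^\top(\hat L_S-L_{X[S]})v|\le2\theta\|v\|_\mu^2$ for all $v\in\mathbb R^S$.

Let $\Pi_S$ restrict a vector to $S$ and subtract its $\mu$-weighted mean on $S$. Then $\|\Pi_Sx\|_\mu^2=\operatorname{Var}_{\mu,S}(x)$. Put $\tilde L_2=\sum_S\Pi_S^\top\hat L_S\Pi_S$.

Laplacians annihilate constants, so $L_{A_{F_2}}=\sum_S\Pi_S^\top L_{X[S]}\Pi_S$. Lemma 8(b) now gives
$$|x^\top(\tilde L_2-L_{A_{F_2}})x|\le2\theta\sum_S\operatorname{Var}_{\mu,S}(x)\le32t\theta\,x^\top L_Ax+64e^{-\phi t}\mu(Z)\|x\|^2. \tag{10}$$
The last coefficient is at most $64\cdot20n^2\sigma/(160n^2)=8\sigma\le\lambda_0$.

Take $F'=F_1\cup F_2$ and $\tilde L=\tilde L_1+\tilde L_2$. Adding (6) and (10) proves the lemma. ∎

**Proof of Theorem 3.** Start with all pairs and $M=n^2\sigma$. Apply Lemma 9 a total of $J$ times, each time replacing $(F,M)$ by $(F\setminus F',M/2)$. Output the sum of the $J$ estimates.

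The pairs left at the end have mass at most $\sigma$, so their Laplacian has norm at most $2\sigma$. The total error is therefore bounded by
$$36t\theta J\,L_A+(10J\lambda_0+2\sigma)I\preceq\gamma L_A+O(\sigma\Lambda^2)I .$$
The number of queries is $O(J\Lambda^7/\theta^2)=O(\Lambda^{16}/\gamma^2)$. ∎

## 6. Pure local privacy and the proof of Theorem 1

Gaussian noise alone is not purely private. It becomes so if the input first receives a perturbation that is zero with high probability. Zou [Zou26] introduced this principle for a selection-only multiplicative-weights process. Here is the form for adaptive Gaussian answers.

**Lemma 10.** Let $\rho,\ell>0$ and $\nu=\sqrt{2\ell/\rho}$. A party holding $w\in\mathbb R^m$ draws, once, a vector $\zeta$ with independent coordinates satisfying
$$\Pr[\zeta_j=k\nu]\propto e^{-\ell|k|}\qquad(k\in\mathbb Z).$$
It answers adaptively chosen queries $(q_r,\sigma_r)$ by $z_r=\langle q_r,w+\zeta\rangle+N(0,\sigma_r^2)$. Suppose that on every transcript
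$$\sum_rq_{r,j}^2/\sigma_r^2\le\rho\qquad\text{for every }j.$$
Then the log-likelihood of every transcript is $\sqrt{2\rho\ell}$-Lipschitz in $w$ with respect to the $\ell_1$ norm. Moreover, $\Pr[\zeta\ne0]\le2me^{-\ell}$.

*Proof.* The last claim follows from $\Pr[\zeta_j\ne0]=2e^{-\ell}/(1+e^{-\ell})$.

Fix a transcript. This also fixes the queries. Up to a factor independent of $w$, its likelihood is
$$\mathcal P(w)=\mathbb E_\zeta\exp\Big(-\sum_r\frac{(z_r-\langle q_r,w+\zeta\rangle)^2}{2\sigma_r^2}\Big).$$
Fix $w$ and $j$, and let $f(y)=\log\mathcal P(w+ye_j)$. This function is continuously differentiable, and it has two further properties.

First, $f(y)+\rho y^2/2$ is convex. Indeed, each term of the expectation becomes log-convex in $y$ after multiplication by $e^{\rho y^2/2}$, and sums of log-convex functions are log-convex.

Second, $|f(y+\nu)-f(y)|\le\ell$. Indeed, shifting $\zeta_j$ by $\nu$ changes its probability by a factor of at most $e^\ell$.

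The tangent-line inequality now gives
$$\ell\ge f(y\pm\nu)-f(y)\ge\pm\nu f'(y)-\rho\nu^2/2 .$$
Hence $|f'(y)|\le\ell/\nu+\rho\nu/2=\sqrt{2\rho\ell}$. ∎

**Proof of Theorem 1.** Let $k=\lceil\log_2n\rceil$ and $\Gamma=\{2^{-1},\dots,2^{-k}\}$. We may assume $Q_\gamma\ge4g^2$. Set
$$\ell=\log\frac{8n^2}\beta,\qquad\rho=\frac{\varepsilon^2}{8\ell},\qquad\sigma_0=\sqrt{2/\rho},\qquad\tau=2g\sigma_0,\qquad\sigma_\gamma=\sigma_0\sqrt{kQ_\gamma}.$$
Then $\tau=O(\Lambda/\varepsilon)$ and $\tau\le\sigma_\gamma=O(\Lambda^9/(\gamma\varepsilon))$. Choose $\kappa_0=O(\Lambda^{11}/\varepsilon)$, with $\kappa_0\ge\tau$, so that the additive term in Theorem 3 with $\sigma=\sigma_\gamma$ is at most $\kappa_0/\gamma$.

*The protocol.*

1. Each vertex $i$ privately draws a perturbation $\zeta^i$ of its row, as in Lemma 10.
2. For each pair $i<j$, vertex $i$ publishes $z_{ij}=G_{ij}+\zeta^i_j+N(0,\sigma_0^2)$. The analyst defines a graph $G^0$ by $G^0_{ij}=\max\{0,z_{ij}-g\sigma_0\}$.
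3. For each $\gamma\in\Gamma$, the analyst runs Theorem 3 on $A=G-G^0$ with $\sigma=\sigma_\gamma$, obtaining $\tilde L_\gamma$. To answer a query $(F,x)$, vertex $i$ publishes
$$\sum_{j:\,ij\in F}(G_{ij}+\zeta^i_j)x_j+N(0,\sigma_\gamma^2),$$
and the analyst subtracts $(G^0_Fx)_i$.
4. The analyst uses the ellipsoid method to find a graph $A'$ with entries in $[0,\tau]$ such that
$$\pm(L_{A'}-\tilde L_\gamma)\preceq\gamma L_{A'}+(2\kappa_0/\gamma)I\qquad\text{for all }\gamma\in\Gamma. \tag{11}$$
If none is found within the time bound below, it takes $A'=0$. The output is $H=G^0+A'$.

*Privacy.* On every transcript, each coordinate of each row accumulates a sum $\sum_rq_{r,j}^2/\sigma_r^2$ of at most
$$\frac1{\sigma_0^2}+\sum_{\gamma\in\Gamma}\frac{Q_\gamma}{\sigma_\gamma^2}=\rho .$$
The vertices use independent randomness. So the likelihood of a transcript is a product of one factor per row and a factor independent of $G$. By Lemma 10, the logarithm of each row's factor is $(\varepsilon/2)$-Lipschitz in that row. The rows of two neighboring graphs differ by at most $2$ in total $\ell_1$ distance. Hence the transcript is $\varepsilon$-DP. This argument does not depend on any accuracy event.

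*Accuracy.* Except with probability $\beta/4$, all the $\zeta^i$ are zero. Except with probability $\beta/4$, all noises in step 2 have magnitude at most $g\sigma_0$. Fix such an outcome of steps 1 and 2. Then
$$0\le A_{ij}\le\min\{G_{ij},\tau\},$$
so $L_A\preceq L_{\bar G}$, and step 3 implements the $\sigma_\gamma$-oracle for $A$ exactly. Except with probability $k\beta/(4n)\le\beta/4$, Theorem 3 gives
$$\pm(L_A-\tilde L_\gamma)\preceq\gamma L_A+(\kappa_0/\gamma)I\qquad\text{for all }\gamma\in\Gamma. \tag{12}$$

Thus $A$ satisfies (11) with slack at least $\tau I$. Every graph with entries in $[0,\tau]$ that is within entrywise distance $\tau/(4n)$ of $A$ is therefore feasible. So the feasible set is convex, lies in a cube of side $\tau$, and contains a cube of side $\tau/(4n)$. The ellipsoid method finds a feasible point in $\operatorname{poly}(n)$ steps.

Fix $x$. Write $\mathcal E=x^\top L_Ax$ and
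$$\mathrm{err}=|x^\top(L_{A'}-L_A)x|=|x^\top(L_H-L_G)x|.$$
For $\gamma\in\Gamma$, (11) and (12) give $\mathrm{err}\le\gamma(2\mathcal E+\mathrm{err})+(3\kappa_0/\gamma)\|x\|^2$. Since $\gamma\le1/2$,
$$\mathrm{err}\le4\gamma\mathcal E+(6\kappa_0/\gamma)\|x\|^2 .$$

Now let $\eta\in(0,1]$ be arbitrary.

- If $\eta\ge4\cdot2^{-k}$, choose $\gamma\in\Gamma$ with $\eta/8<\gamma\le\eta/4$. This gives $\mathrm{err}\le\eta\mathcal E+(48\kappa_0/\eta)\|x\|^2$.
- Otherwise $\eta<4/n$. Both $L_A$ and $L_{A'}$ lie between $0$ and $n\tau I$, so $\mathrm{err}\le n\tau\|x\|^2\le(4\kappa_0/\eta)\|x\|^2$.

The theorem follows with $\kappa=48\kappa_0$. ∎

If only one value of $\gamma$ is wanted, one scale in step 3 suffices. The protocol then has $O(\Lambda^{16}/\gamma^2)$ rounds, which is polylogarithmic for constant $\gamma$.

## 7. Optimality

Lower bounds of the following orders are essentially known [EKKL20, FLP+26, EKK+26]. We include a short proof of the exact form needed here.

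**Proposition 11.** Let $0<\varepsilon\le1$ and $\delta\le\varepsilon/100$. Suppose an $(\varepsilon,\delta)$-DP algorithm outputs a symmetric matrix $\tilde L$ such that
$$\pm(\tilde L-L_G)\preceq\gamma L_G+\lambda I$$
with probability at least $7/8$, on every graph of maximum unweighted degree at most $\Delta\le n-1$. Then, with $w=\lfloor1/\varepsilon\rfloor$,
$$\gamma w\Delta+\lambda\ge w\sqrt\Delta/6 .$$

*Proof.* Let $G$ be a star with center $o$ and $\Delta$ leaves. Give edge $oj$ the weight $wb_j$, where the bits $b_j$ are independent and uniform.

By group privacy, two inputs that differ in one bit give $(1,e/100)$-indistinguishable outputs. So any guess of $b_j$ is wrong with probability at least $(1-e/100)/(1+e)>1/4$.

Put $N=\gamma L_G+\lambda I$. On the success event,
$$|e_o^\top(\tilde L-L_G)v|\le(e_o^\top Ne_o)^{1/2}(v^\top Nv)^{1/2}\le\gamma w\Delta+\lambda$$
for every unit vector $v$ supported on the leaves. Hence $\sum_j(\tilde L_{oj}+wb_j)^2\le(\gamma w\Delta+\lambda)^2$.

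Guess $b_j$ by rounding $-\tilde L_{oj}/w$ to the nearest bit. On the success event this makes at most $4(\gamma w\Delta+\lambda)^2/w^2$ mistakes. Taking expectations,
$$\frac\Delta4\le\frac{4(\gamma w\Delta+\lambda)^2}{w^2}+\frac\Delta8,$$
which implies the claim. ∎

With $\gamma=0$, the proposition gives operator-norm error $\Omega(\sqrt\Delta/\varepsilon)$. This matches Corollary 2(1).

For $0<\gamma\le1/12$, take $\Delta=\min\{n-1,\lfloor(12\gamma)^{-2}\rfloor\}$. Then $\lambda\ge w\sqrt\Delta/12$. This is matched by Theorem 1 when $\gamma\ge n^{-1/2}$, and by Corollary 2(1) otherwise.

So for $\varepsilon\le1$ and $0<\gamma\le1/12$, the best possible additive error in (1) is
$$\lambda=\tilde\Theta\!\left(\frac1\varepsilon\min\Big\{\frac1\gamma,\ \sqrt n\Big\}\right).$$
It is attained in polynomial time, with pure privacy, in the interactive local model.

## References

- [ACD+25] A. Aamand, J. Y. Chen, M. Dalirrooyfard, S. Mitrović, Y. Nevmyvaka, S. Silwal, Y. Xu. Breaking the $n^{1.5}$ additive error barrier for private and efficient graph sparsification via private expander decomposition. ICML 2025. arXiv:2507.01873.
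- [AU19] R. Arora, J. Upadhyay. On differentially private graph sparsification and applications. NeurIPS 2019.
- [BBDS12] J. Blocki, A. Blum, A. Datta, O. Sheffet. The Johnson–Lindenstrauss transform itself preserves differential privacy. FOCS 2012.
- [BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
- [CDFZ24] R. Chandra, M. Dinitz, C. Fan, Z. Zou. Differentially private algorithms for graph cuts: a shifting mechanism approach and more. arXiv:2407.06911.
- [DMN23] M. Dalirrooyfard, S. Mitrović, Y. Nevmyvaka. Nearly tight bounds for differentially private min $s$-$t$ and multiway cut. arXiv:2312.16370.
- [EKK+26] M. Eliáš, G. Kamath, J. Kulkarni, G. Z. Li, J. Liu, S. Mahabadi, P. Peng, J. Tarnawski, H. Xu, Z. Zou. Polynomial-time differentially private synthetic graph release with nearly-linear additive error. arXiv:2611.06670.
- [EKKL20] M. Eliáš, M. Kapralov, J. Kulkarni, Y. T. Lee. Differentially private release of synthetic graphs. SODA 2020.
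- [FLP+26] C. Fan, J. Liu, P. Peng, H. Xu, Z. Zou. Private approximation of graph spectra and cuts via spectral amplifiers. arXiv:2607.18846.
- [GRU12] A. Gupta, A. Roth, J. Ullman. Iterative constructions and private data release. TCC 2012.
- [HP14] M. Hardt, E. Price. The noisy power method: a meta algorithm with applications. NIPS 2014.
- [HR10] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
- [HR13] M. Hardt, A. Roth. Beyond worst-case analysis in private singular vector computation. STOC 2013.
- [KVV04] R. Kannan, S. Vempala, A. Vetta. On clusterings: good, bad and spectral. J. ACM, 2004.
- [LM26] C. Liu, B. Meng. Tight bounds for differentially private cut release. arXiv:2611.19538.
- [LUZ24] J. Liu, J. Upadhyay, Z. Zou. Optimal bounds on private graph approximation. SODA 2024. arXiv:2309.17330.
- [ST11] D. Spielman, S.-H. Teng. Spectral sparsification of graphs. SIAM J. Comput., 2011.
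- [UUA21] J. Upadhyay, S. Upadhyay, R. Arora. Differentially private analysis on graph streams. AISTATS 2021.
- [Zou26] Z. Zou. Pure differentially private query release via Laplace input smoothing. arXiv:2611.04721.
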